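\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\wT}{\widetilde T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ax}{ax}

\title[Dihedral angles determine polyhedral $3$-manifolds]{Dihedral angles determine hyperbolic $3$-manifolds with convex polyhedral boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact hyperbolic $3$-manifold with convex polyhedral boundary is known to be locally determined by its dihedral angles. We prove that it is globally determined by them when its boundary components have genus at least two. This solves the Stoker problem for such manifolds. No assumption is made on the size of the angles, the valence of the vertices, the topology of the faces or the incompressibility of the boundary. As in the work of Dular and Schlenker on bending laminations, the proof approximates the angle map by injective maps.
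\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact connected oriented $3$-manifold with non-empty boundary, and every component of $\partial M$ has genus $\geq2$. A \emph{polyhedral structure} on $M$ is a hyperbolic metric in which every point has a neighborhood isometric to an open subset of a convex polyhedron of $\HH^3$. Its edges and vertices form the \emph{edge graph} $G\subset\partial M$. An edge is a segment or a closed geodesic, a vertex has any valence $\geq3$, and a face is a totally geodesic surface which need not be a disc. Each edge $e$ has a length $\ell_e$ and an \emph{exterior dihedral angle} $\theta_e\in(0,\pi)$. The weighted graph $(G,\theta)$ is the polyhedral counterpart of the bending lamination of a convex core.

Stoker asked in 1968 to what extent a convex polyhedron is determined by its dihedral angles \cite{Sto}; see \cite{WX} for Euclidean polyhedra and \cite{RH,Bel22} for hyperbolic ones. We consider the same problem for $M$: \emph{does $(G,\theta)$ determine the polyhedral structure?} The double of a polyhedral structure is a closed cone-manifold with cone angles $2(\pi-\theta_e)<2\pi$. So the problem is also a case of the global rigidity question for hyperbolic cone-manifolds.

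The local problem is solved. Mazzeo and Montcouquiol proved infinitesimal rigidity \cite{MM}, extending work of Hodgson and Kerckhoff \cite{HK}. Montcouquiol \cite{Mon} and Weiss \cite{We13} showed that the angles are local coordinates. To our knowledge, the global problem had been solved in the following cases.
\begin{itemize}
\item There are no vertices. This is due to Bonahon and Otal \cite{BO}. It is the rational case of Thurston's bending conjecture, which was later proved in general by Dular and Schlenker \cite{DS24} and extended by Dular \cite{Du25,Du26}.
\item All interior angles are at most $\pi/2$, by the cone-manifold theorems of Kojima \cite{Koj} and Weiss \cite{We07}. Their method is to decrease the cone angles. For larger angles this can make a cone-manifold degenerate \cite{Yos}.
\item All vertices are trivalent and all faces are discs. The angles then determine the dual metric, which determines the structure by a theorem of Prosanov \cite{Pro}.
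\end{itemize}
Structures with ideal vertices were studied by Schlenker \cite{Sch}. None of the three cases allows a vertex of valence $\geq4$. The difficulty is that the link of such a vertex is not determined by the dihedral angles. Our result removes all three restrictions.

\begin{theorem*}
Let $P$ and $P'$ be compact connected orientable hyperbolic $3$-manifolds with non-empty convex polyhedral boundary, all of whose boundary components have genus $\geq2$. Let $h\colon P\to P'$ be a homeomorphism which maps the edge graph of $P$ onto that of $P'$ and preserves the dihedral angles. Then $h$ is homotopic to an isometry.
\end{theorem*}

\subsection{Outline of the proof}
We follow the scheme of \cite{DS24} and \cite{Du25}. There, a bending map is written as a limit of open embeddings, which by an argument of Finney \cite{Fin} keeps its fibres from having separate pieces. Real-analyticity then reduces each fibre to a point.

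Our approximating maps are the following. Given a triangulation $T$ of $\partial M$, let $\cA_T$ be the space of polyhedral structures whose edge graph is dual to $T$. For $p\geq1$ put
\[
\Theta_p\colon\cA_T\to(0,\infty)^{E(T)},\qquad \Theta_p=\big(\theta_e\,\ell_e^{-1/p}\big)_e .
\]
As $p\to\infty$, $\Theta_p$ converges to the angle map. The structures we want to compare lie in the boundary of $\cA_T$. Some edges have collapsed there, and we know nothing about their angles. The factor $\ell_e^{-1/p}$, which acts like a barrier in an interior point method, erases exactly this information in the limit.

We show that $\Theta_p$ is injective, for large $p$, on structures of bounded geometry whose image is near a generic point (Theorem~\ref{thm:inj}). We then show that two structures with the same $(G,\theta)$ are approximated by two points of one such fibre of $\Theta_p$ (Section~\ref{sec:approx}). The fibres of the angle map are not known in advance to be compact, so we replace real-analyticity by an upper bound on the Hessian of the volume. A bound on the Hessian of the dual volume plays a similar part for the induced metric on the convex core in \cite{DS26}.

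\subsection{Strategy of the proof of injectivity}
Suppose that $\Theta_p=w$ has two solutions. We deform $(T,w)$ and follow both of them, using four ingredients.
\begin{enumerate}[label=\Roman*.]
\item For large $p$, the map $\Theta_p$ is a local diffeomorphism wherever the edge lengths are bounded above and the volume is bounded below (\S\ref{sec:semi}, \S\ref{sec:cont}).
\item Under the same bounds no edge or face collapses, and solutions can be followed through elementary changes of $T$ (\S\ref{sec:cont}).
\item The volume stays bounded below when $w$ increases. The lengths stay bounded above unless certain cycles of $T$ reach length $2\pi$ (\S\ref{sec:walls}).
\item These cycles can be avoided by modifying $T$, until all weights exceed $\pi/2$. Prosanov's theorem then applies (\S\ref{sec:inj}).
\end{enumerate}
Increasing the exterior angles until a known rigidity theorem applies is the method of \cite{Koj,BO}. Belletti deforms polyhedra in this way, through changes of combinatorics, in \cite{Bel21}.

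\subsection{Further directions}
The assumption on the genus excludes the ball and the solid torus, which we do not treat. Nor do we treat cusps or ideal vertices. The convex hull of a finite set in a convex co-compact manifold may be bent along an irrational lamination as well as along a graph. A rigidity theorem for such hulls would contain both our result and \cite{DS24}.

\section{Background}

\subsection{Polyhedral structures}\label{sec:chart}
We view $\HH^3$ as a hyperboloid in $\R^{3,1}$. A spacelike vector $n$ defines the half-space $\ip xn\leq0$. Let $\Gamma=\pi_1(M)$. A polyhedral structure has the form $P=K/\rho(\Gamma)$, where $K\subset\HH^3$ is convex and $\rho$ is convex co-compact and non-elementary. We identify $P$ with the conjugacy class of $(\rho,K)$. Convergence means convergence of $\rho$ and local Hausdorff convergence of $K$. Sums over edges or faces are taken over $\Gamma$-orbits.

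Conjugacy classes of convex co-compact representations form a manifold of dimension $-3\chi(\partial M)$. Near a structure $P_0$ we use the following \emph{chart}. Choose a smooth slice of representations through $\rho_0$ and a compact neighborhood $W$ of $P_0$ in $\HH^3/\rho_0(\Gamma)$. Choose a smooth family of $\rho$-equivariant embeddings $D_\rho\colon\widetilde W\to\HH^3$, equal to the inclusion at $\rho_0$ \cite[I.1.7]{CEG}. Since $W$ is parallelizable, they lift to equivariant orthonormal frames $g_\rho\colon\widetilde W\to SO_0(3,1)$. Structures near $P_0$ become subsets of $W$. By convexity, $P\to P_0$ if and only if $\rho\to\rho_0$ and the volume of the symmetric difference of $P$ and $P_0$ tends to $0$.

\subsection{Simple structures}
Triangulations of $\partial M$ are simplicial, and $\wT$ is the lift of $T$ to the boundary of the universal cover of $M$. Let $\cN_T$ be the space of conjugacy classes of pairs $(\rho,(n_i))$, where $(n_i)$ is an equivariant family of unit spacelike vectors indexed by the vertices of $\wT$. It is a manifold of dimension $3|V(T)|-3\chi(\partial M)=|E(T)|$.

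Let $\cA_T\subset\cN_T$ be the open set where the half-spaces cut out a polyhedral structure on $M$ with edge graph dual to $T$. A vertex $i$ of $\wT$ then corresponds to a compact face $F_i\subset n_i^\perp$, and a triangle $\sigma$ to a vertex $x_\sigma$. On $\cA_T$ we have the Schl\"afli formula $2\,d\Vol=\sum_e\ell_e\,d\theta_e$. Put
\[
\cA_T(L)=\{P\in\cA_T:\ \max_e\ell_e\leq L,\ \Vol(P)\geq1/L\}.
\]

\begin{lemma}\label{lem:compact}
Every sequence in $\cA_T(L)$ has a subsequence which converges to a polyhedral structure $(\rho,K)$, and along which all $x_\sigma$ and $n_i$ converge. The limits of the faces $F_i$ form a locally finite cover of $\partial K$ with disjoint interiors.
\end{lemma}
\begin{proof}
The retraction onto the convex core is $1$-Lipschitz, so each closed curve of $\partial M$ has bounded length on the boundary of the core. The induced metric on that boundary therefore stays in a compact subset of Teichm\"uller space. So does the conformal structure at infinity \cite{BC}. By the Ahlfors--Bers theorem the holonomies subconverge to a convex co-compact $\rho$ (see also \cite[Theorem 1.1]{DS26}).

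The stabilizer of the component of $\wT$ containing $\sigma$ is non-elementary, and each of its elements moves $x_\sigma$ a bounded distance. Hence $x_\sigma$ is bounded. After extraction, the finitely many orbits of vertices and normals converge. The limit faces are locally finite because $\rho$ is discrete. The volume bound shows that $K$ has non-empty interior.
\end{proof}

\begin{lemma}\label{lem:principal}
In Lemma~\ref{lem:compact}, suppose that $\lim\ell_e>0$ implies $\lim\theta_e>0$. Then each face of $K$ is the limit of exactly one $F_i$, and the other $F_i$ converge to segments or points.
\end{lemma}
\begin{proof}
A limit edge of positive length lies in two distinct support planes, hence in an edge of $K$. A two-dimensional limit face is bounded by such edges, so it is a whole face of $K$.
\end{proof}

We call $i$ \emph{principal} when $F_i$ converges to a face of $K$.

\subsection{The dual metric}
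For $P\in\cA_T$, let $K^*$ be $\wT$ with each triangle made spherical, with side lengths $\theta_e$. The angles of these triangles at $i$ are the exterior angles of the polygon $F_i$, so their sum exceeds $2\pi$. Closed geodesics of $K^*$ are longer than $2\pi$. For compact polyhedra this is proved by Rivin and Hodgson \cite{RH}, and our case follows by intersecting $K$ with a large compact polyhedron. Hence every component of $K^*$ is CAT(1) \cite[II.5.4]{BH}.

In a CAT(1) space, a closed curve of length $\lambda<2\pi$ lies in a ball of radius $\lambda/4$, and that ball is convex and contractible. No component of $K^*$ is a sphere, so we obtain the following.

\begin{lemma}\label{lem:disc}
A simple closed curve of length $\lambda<2\pi$ in $K^*$ bounds a unique disc. This disc lies in a ball of radius $\lambda/4$.
\end{lemma}

Prosanov proves that a polyhedral structure whose faces are compact polygons is determined up to isotopy by its dual metric. We need this special case.

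\begin{theorem}[Prosanov \cite{Pro}]\label{thm:pro}
Two points of $\cA_T$ with the same angles are equal.
\end{theorem}

\subsection{Vector fields on polyhedral manifolds}
A section of a vector bundle over $P$ is \emph{tame} if it is bounded, is smooth away from the vertices, and has derivative $O(1/r)$, where $r$ is the distance to the vertices. Tame sections belong to $H^1$. If linear boundary conditions can be met smoothly for the two faces at each closed edge, then they can all be met by one tame section: use a partition of unity which is homogeneous of degree $0$ near the vertices. We use two standard facts.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} An $H^1$ vector field whose normal (respectively tangential) part vanishes on the faces is an $H^1$-limit of smooth fields which have the same property and vanish near the edges. To see this, truncate, cut off near the edges (which have capacity zero), reflect across the faces and mollify.
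\item\label{H2} If $X$, $\dv X$ and $\curl X$ are in $L^2$, and the normal or the tangential trace of $X$ vanishes, then $X\in H^1$. This is Gaffney's inequality on locally convex domains \cite{Mit,MTV}.
\end{enumerate}

Given a smooth function $f_i$ on each closed face, put
\[
\mathcal E(f)=\sum_{e=ij}\int_e\frac{\cos\theta_e\,(f_i^2+f_j^2)-2f_if_j}{\sin\theta_e}.
\]
The next lemma is the polyhedral form of Reilly's formula \cite{Rei}.

\begin{lemma}\label{lem:reilly}
If $X\in H^1$ and $\ip X{n_i}=f_i$ on each face, then
\[
\mathcal E(f)=\int_P\big(|\nabla X|^2-|\curl X|^2-(\dv X)^2-2|X|^2\big)-2\int_{\partial P}\ip X{\nabla f}.
\]
\end{lemma}
\begin{proof}
By \ref{H1} we may assume that $X$ is tame. The first integrand is the divergence of $\nabla_XX-(\dv X)X$. The normal component of this field on $F_i$ is $2\ip X{\nabla f_i}-\dv_{F_i}(f_iX^\top)$. The outward conormal of $F_i$ along $e=ij$ is
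\begin{equation}\label{eq:m}
m=(n_j-\cos\theta_e\,n_i)/\sin\theta_e ,
\end{equation}
so $\ip Xm=(f_j-\cos\theta_e\,f_i)/\sin\theta_e$. Apply the divergence theorem on $P$, and then on each face.
\end{proof}

\section{Semiconcavity}\label{sec:semi}

By the Schl\"afli formula, $\sum\dot\ell_e\dot\theta_e$ is twice the Hessian of the volume as a function of the angles. This section bounds it from above, uniformly as edges and faces collapse. The norm $\|v\|$ is defined in \eqref{eq:norm}.

\begin{proposition}\label{prop:semi}
Fix $T$, $L$ and a polyhedral structure $P_0$. There are a neighborhood $\cU$ of $P_0$ and a constant $C$ such that, for every $P\in\cA_T(L)\cap\cU$ and every tangent vector $v$ at $P$,
\begin{equation}\label{eq:semi}
\sum_e\dot\ell_e\dot\theta_e+\frac{\|v\|^2}C\leq\sum_e\frac{\ell_e\dot\theta_e^2}{\theta_e}+C\Big(\sum_e\ell_e|\dot\theta_e|\Big)^2 .
\end{equation}
\end{proposition}

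\subsection{The second variation}
Let $P$ be any polyhedral structure in the chart of $P_0$. A \emph{deformation} $v=(\dot\rho,(\dot n_i))$ consists of a tangent vector to the slice and vectors $\dot n_i\perp n_i$, one for each face of $K$, satisfying the linearized equivariance condition. The planes through a vertex are not required to stay concurrent.

Let $A=\dot g_\rho g_\rho^{-1}$, seen as a function from $K$ to $\mathfrak{so}(3,1)$. It is linear in $\dot\rho$, and
\begin{equation}\label{eq:A}
A(\rho(\gamma)x)=\rho(\gamma)A(x)\rho(\gamma)^{-1}+\dot\rho(\gamma)\rho(\gamma)^{-1}.
\end{equation}
At a point $x$ we identify $S\in\mathfrak{so}(3,1)$ with the pair of tangent vectors $(X,Y)$ such that $Sx=X$ and $Sz=Y\times z+\ip Xzx$ for $z\perp x$. Write $dA=(a,b)$. On $F_i$ put
\[
\xi_i=\dot n_i-An_i=\xi_i^\top+\varphi_ix,\qquad\varphi_i=-\ip{\xi_i}x .
\]
By \eqref{eq:A}, the objects $a$, $b$ and $\xi$ descend to $P$. The function $\varphi$ is the normal velocity of $\partial P$ in $W$. Let $f^0,\dots,f^3$ be the coordinates of $\xi$ in the frame $g_\rho$, and set
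\begin{equation}\label{eq:norm}
\|v\|^2=|\dot\rho|^2+\sum_k\int_{\partial P}(f^k)^2 .
\end{equation}
Along $F_i$ we have $d\xi_i=-(dA)n_i$. So the derivatives of $\xi_i$ and $f_i^k$ are linear in $(\xi_i,\dot\rho)$, with coefficients continuous in $(\rho,x,n_i)$.

For an edge $e=ij$ of $F_i$, let $m$ be as in \eqref{eq:m}, and let $t$ be the unit tangent with $m\times t=n_i$. Let $J$ be the field normal to $e$ with $\ip J{n_i}=\varphi_i$ and $\ip J{n_j}=\varphi_j$. Denote by $[\,\cdot\,]$ the value at the end of $e$ minus the value at its start; this is $0$ on a closed edge. If $m'$ is the conormal of $F_j$, then
\begin{equation}\label{eq:thetadot}
\dot\theta_e=-\ip{\xi_i}m-\ip{\xi_j}{m'},\qquad
\ip Jm=\ip x{\cos\theta_e\,\xi_i-\xi_j}/\sin\theta_e .
\end{equation}
Summing over pairs of a face and one of its edges, define
\[
Q(v)=\sum_{(i,e)}\big[\ip{\xi_i}t\ip Jm\big]-\sum_e\dot\theta_e\int_e\ip{a(t)}t .
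\]

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item If $P\in\cA_T$, then $Q(v)=-\sum\dot\ell_e\dot\theta_e$.
\item Let $\zeta_i(z)=\ip{n_i}{\xi_i^\top\times a(z)}-\varphi_i\ip{n_i}{b(z)}$. Then
\[
Q(v)+\sum_e\ell_e\dot\theta_e^2\cot\theta_e=\sum_k\mathcal E(f^k)+\sum_i\int_{F_i}d\zeta_i .
\]
\item For smooth $\psi$ on $W$, we have $\sum_e\dot\theta_e\int_e\psi=-\sum_i\int_{F_i}\dv_{F_i}(\psi\,\xi_i^\top)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At a vertex put $y=\dot x-Ax$. Then $\ip ym=\ip Jm$ and $\dot\ell_e=[\ip yt]+\int_e\ip{a(t)}t$. By \eqref{eq:thetadot},
\[
-\sum_e\dot\ell_e\dot\theta_e=\sum_{(i,e)}\big[\ip{\xi_i}m\ip yt\big]-\sum_e\dot\theta_e\int_e\ip{a(t)}t .
\]
The quantity $\ip{\xi_i}m\ip yt-\ip{\xi_i}t\ip ym=\ip{n_i}{\xi_i^\top\times y}$ depends only on the face and the vertex. Its brackets therefore cancel around $F_i$.

(2) Along $e$ we have $x'=t$ and $t'=x$. Put $\eta=(\cos\theta_e\,\xi_i-\xi_j)/\sin\theta_e$. The derivative of $\ip{\xi_i}t\ip Jm$ is
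\[
\ip{\xi_i}x\ip\eta x+\ip{\xi_i}t\ip\eta t+\ip{b(t)}m\ip Jm-\ip{\xi_i}t\ip{a(t)}m .
\]
Summed over the two faces, the first two terms are the contribution of the $x$- and $t$-components of $\xi$ to the integrand of $\sum_k\mathcal E(f^k)$. The remaining components of $\xi_i$ and $\xi_j$ are multiples of $m$ and $m'$. Since $\ip m{m'}=-\cos\theta_e$, they contribute $\dot\theta_e^2\cot\theta_e$.

The third term equals $\ip{b(t)}J-\varphi_i\ip{n_i}{b(t)}$. Here $\ip{b(t)}J$ cancels between the two faces, because $t$ changes sign. The fourth term combines with the share $\ip{\xi_i}m\ip{a(t)}t$ of $-\dot\theta_e\ip{a(t)}t$ to give $\ip{n_i}{\xi_i^\top\times a(t)}$. Stokes' formula on $F_i$ concludes.

(3) This follows from \eqref{eq:thetadot} and the divergence theorem.
\end{proof}

\subsection{Deformations preserving the angles}
The next lemma rests on the Calabi--Weil identity, as do \cite{HK,MM}. For deformations that keep the vertices, it amounts to the infinitesimal rigidity theorem of \cite{MM}; see also \cite{Win}. What we need is the sign of $Q$ when vertices split.

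\begin{lemma}\label{lem:pos}
If $v\neq0$ and $\dot\theta_e=0$ for every edge, then $Q(v)>0$.
\end{lemma}
\begin{proof}
The differential of an $\mathfrak{so}(3,1)$-valued function $(X,Y)$ is the pair $(\alpha,\beta)$ given by
\[
\alpha(z)=\nabla_zX-Y\times z,\qquad\beta(z)=\nabla_zY+X\times z .
\]
Define $\ax\alpha$ by $\alpha(z)-\alpha^*(z)=\ax\alpha\times z$, and put $q(\alpha)=\tr(\alpha^2)-(\tr\alpha)^2$. Then $\ax\alpha=\curl X-2Y$ and $\ax\beta=\curl Y+2X$. Moreover
\[
d^\nabla\alpha(z,z')=\beta(z')\times z-\beta(z)\times z',\qquad d^\nabla\beta(z,z')=\alpha(z)\times z'-\alpha(z')\times z .
\]
It follows that
\begin{equation}\label{eq:weil}
\dv\ax\alpha=-2\tr\beta,\qquad\dv\ax\beta=2\tr\alpha,\qquad d\langle\alpha\wedge\beta\rangle=(q(\alpha)+q(\beta))\,d\Vol .
\end{equation}

Call an equivariant section $s=(X,Y)$ \emph{admissible} if it is in $H^1$ and $sn_i=\xi_i$ on $F_i$. This means $\ip X{n_i}=\varphi_i$ and $Y\times n_i=\xi_i^\top$. The hypothesis $\dot\theta_e=0$ says that $\ip{\xi_i}{n_j}+\ip{\xi_j}{n_i}=0$, so a tame admissible section $s_0$ exists. Let $(\alpha,\beta)=d(A+s)$. We claim that, for every admissible $s$,
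\begin{equation}\label{eq:Qint}
Q(v)=\int_Pq(\alpha)+q(\beta).
\end{equation}

By \ref{H1} we may assume that $s$ is tame. The vector $(A+s)n_i=\dot n_i$ is constant on $F_i$. Hence, for $z$ tangent to $F_i$, the vector $\alpha(z)$ is tangent and $\beta(z)$ is normal. So $\langle\alpha\wedge\beta\rangle$ vanishes on the faces. Apply Stokes' formula outside the balls of radius $r$ around the vertices. On the small spheres, $\langle\alpha\wedge\beta\rangle=d\ip X{\nabla Y}+O(1/r)$. Along their intersections with $F_i$, we have $\ip X{\nabla Y}=\varphi_i\,d\ip Y{n_i}+O(1)$. Letting $r\to0$ gives
\[
\int_Pq(\alpha)+q(\beta)=\sum_{(i,e)}\big[\varphi_i\ip Y{n_i}\big].
\]
Now $\varphi_i\ip Y{n_i}=\ip JY-\ip Jm\ip Ym$ and $\ip Ym=-\ip{\xi_i}t$. The brackets of $\ip JY$ cancel between the two faces of each edge. This proves \eqref{eq:Qint}.

We now choose $s$. Let $(\alpha_0,\beta_0)=d(A+s_0)$. Consider the $L^2$ fields with curl in $L^2$ and vanishing tangential trace. By the Lax--Milgram theorem there is such a field $Y$ with
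\[
\int_P\ip{\curl Y+\ax\beta_0}{\curl Y'}+\ip{4Y-2\ax\alpha_0}{Y'}=0
\]
for all such $Y'$. Put $X=-\frac12(\curl Y+\ax\beta_0)$ and $s=s_0+(X,Y)$. Then $\ax\alpha=\ax\beta=0$ in the sense of distributions, and \eqref{eq:weil} gives $\tr\alpha=\tr\beta=0$. In particular $X$ and $Y$ have divergence and curl in $L^2$. The normal trace of $\curl Y$ vanishes. So does that of $\ax\beta_0$, because $\beta_0$ sends tangent vectors to normal ones. By \ref{H2}, the section $s$ is admissible.

Since $\alpha$ and $\beta$ are symmetric and traceless, \eqref{eq:Qint} reads $Q(v)=\int|\alpha|^2+|\beta|^2$. If this vanishes, then $A+s$ is a constant $S$, and $\dot n_i=Sn_i$. By \eqref{eq:A}, $\dot\rho$ is then a coboundary. It is tangent to the slice, so $\dot\rho=0$. Thus $S$ commutes with $\rho(\Gamma)$, so $S=0$ and $v=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:semi}}
Write $\widetilde Q=Q+\sum\ell_e\dot\theta_e^2\cot\theta_e$. Suppose that the proposition fails. Since $\cot\theta\leq1/\theta$, there are $P_\nu\in\cA_T(L)$ converging to $P_0$, and tangent vectors $v_\nu$, such that
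\begin{equation}\label{eq:contra}
\widetilde Q(v_\nu)+\nu\Big(\sum\ell_e|\dot\theta_e|\Big)^2<\|v_\nu\|^2/\nu .
\end{equation}
We may assume that $P_\nu$ converges as in Lemma~\ref{lem:compact}.

Solving a Neumann problem, let $X^k$ be the gradient field on $P_\nu$ with constant divergence and normal component $f^k$. It lies in $H^1$: subtract a tame field with the same normal component and use \ref{H2}. Lemmas~\ref{lem:reilly} and~\ref{lem:Q}(2) give
\begin{equation}\label{eq:garding}
\widetilde Q=\sum_k\int|\nabla X^k|^2+R .
\end{equation}
Here $R$ is the sum of $-\sum_k\int\big((\dv X^k)^2+2|X^k|^2\big)$ and the boundary integral of a quadratic form in $(X^k,\dot\rho)$, whose coefficients are continuous in $(\rho,x,n)$. Normalize $v_\nu$ by
\begin{equation}\label{eq:normal}
|\dot\rho|^2+\sum_k\Big(\int_{P_\nu}|X^k|^2+\int_{\partial P_\nu}|X^k|^2\Big)=1 .
\end{equation}
Then $\|v_\nu\|\leq1$. The term $R$ is bounded, because $\dv X^k=\int_{\partial P_\nu}f^k/\Vol(P_\nu)$. By \eqref{eq:contra} and \eqref{eq:garding}, the $X^k$ are bounded in $H^1$ and $\sum\ell_e|\dot\theta_e|\to0$.

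Slide along a smooth vector field transverse to $\partial P_0$. This gives uniformly bi-Lipschitz maps $P_0\to P_\nu$. By convexity, their differentials tend to the identity almost everywhere on $P_0$ and on $\partial P_0$. Pull back and extract a subsequence. Then $\dot\rho$ converges, and the $X^k$ converge weakly in $H^1(P_0)$ and strongly in $L^2(P_0)$ and $L^2(\partial P_0)$. The limits are gradient fields of constant divergence, and they satisfy \eqref{eq:normal}. Their normal components define a limit $\xi$.

A face of the universal cover of $P_0$ is tiled by limit faces. The vector $\xi+An$ is constant on each tile. It is locally in $H^{1/2}$, so it has no jumps, and it is constant on the face. Thus the limit data come from a deformation $v$ of $P_0$. Passing to the limit in Lemma~\ref{lem:Q}(3) gives $\dot\theta_e=0$ on every edge of $P_0$. Formula \eqref{eq:garding} holds on $P_0$ too, and $R$ passes to the limit. Hence
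\[
Q(v)=\widetilde Q(v)\leq\liminf\widetilde Q(v_\nu)\leq0 .
\]
Lemma~\ref{lem:pos} gives $v=0$. The limit fields are then gradients of harmonic functions with zero Neumann data, so they vanish. This contradicts \eqref{eq:normal}.\qed

\section{Properness}\label{sec:proper}

A \emph{weighted triangulation} is a pair $(T,w)$ with $w\in(0,\infty)^{E(T)}$. A \emph{$p$-solution} is a point $P\in\cA_T$ with $\Theta_p(P)=w$, that is,
\begin{equation}\label{eq:sol}
\ell_e=(\theta_e/w_e)^p\quad\text{for all }e .
\end{equation}
The goal of this section is to follow $p$-solutions as $(T,w)$ varies.

\subsection{Continuation of solutions}\label{sec:cont}
A \emph{path} of weighted triangulations is a finite concatenation of the following moves, all triangulations being simplicial.
\begin{itemize}
\item A piecewise smooth change of weights on a fixed $T$.
\item A \emph{flip}. The weight of one edge increases to $\infty$. That edge is replaced by the other diagonal, whose weight decreases from $\infty$.
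\item The \emph{removal} of a trivalent vertex, whose three edges have a common weight increasing to $\infty$. The reverse move is an \emph{insertion}.
\end{itemize}
At a transition time, let $T_0$ be the cell decomposition formed by the edges of finite weight. A $p$-solution is then a structure with edge graph dual to $T_0$ that satisfies \eqref{eq:sol} on $T_0$. At other times put $T_0=T$.

\begin{proposition}\label{prop:cont}
Fix $L$ and finitely many triangulations, and let $p$ be large enough. Along any path using only these triangulations, a $p$-solution extends to a unique continuous family of $p$-solutions, forwards and backwards, as long as $\max\ell_e\leq L$ and $\Vol\geq1/L$. In particular, two such families never merge.
\end{proposition}
\begin{proof}
We prove local existence and uniqueness, and then closedness.

\emph{Changes of weights and flips.} By Lemma~\ref{lem:compact}, finitely many of the neighborhoods in Proposition~\ref{prop:semi} cover $\cA_T(L+1)$. Let $v$ be in the kernel of the differential of $(\ell_e\theta_e^{-p})_e$, so that $\dot\ell_e=p\ell_e\dot\theta_e/\theta_e$. By \eqref{eq:semi} and the Cauchy--Schwarz inequality,
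\[
p\sum\ell_e\dot\theta_e^2/\theta_e+\|v\|^2/C\leq\Big(1+C\sum\ell_e\theta_e\Big)\sum\ell_e\dot\theta_e^2/\theta_e .
\]
For large $p$ this forces $v=0$. So $(\ell_e\theta_e^{-p})_e$ is a local diffeomorphism.

Near a solution at which $e$ is being flipped, $\ell_e$ extends to a smooth signed function on $\cN_T$. It is positive exactly on $\cA_T$. Inequality \eqref{eq:semi} holds at this solution by continuity. So the same argument applies on each side of the flip.

\emph{Insertions and removals.} Let $P\in\cA_{T_0}$ be a solution and let $x$ be the vertex to be truncated. Let $\Delta$ be the spherical triangle spanned by the normals $n_1,n_2,n_3$ at $x$. For $y\in\Delta$, let $\vartheta_a$ be the distance from $y$ to $n_a$, and let $m_a$ be the unit vector at $y$ pointing to $n_a$. The function $u=\sum\vartheta_a^{p+1}/(p+1)$ has gradient $-\sum\vartheta_a^pm_a$, and its Hessian is at least $\sum\vartheta_a^p\cot\vartheta_a$. At a critical point,
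\[
\sum_a\frac{\vartheta_a^p}{\sin\vartheta_a}\,n_a=\Big(\sum_a\vartheta_a^p\cot\vartheta_a\Big)y ,
\]
so the Hessian is positive definite there. Also $-\nabla u$ points inwards along $\partial\Delta$. Hence $u$ has exactly one critical point $y_0$, which is interior and non-degenerate.

Write the new normal as $n_c=\cosh s\;y-\sinh s\;x$. For $y$ near $y_0$ and small $s>0$, we obtain a point of $\cA_T$. The new edges have lengths $s\lambda_a$, where $\lambda_a$ is smooth and positive up to $s=0$, and $\sum\lambda_am_a=0$ at $s=0$. So at $s=0$, the two equations saying that the ratios $\vartheta_a^p/\lambda_a$ agree are an invertible linear transform of $\nabla u=0$. Together with the previous step for $T_0$, the implicit function theorem gives a unique curve of solutions near $(P,y_0,0)$. The common value $\tau$ of $w^{-p}$ on the new edges is a regular parameter on it.

Conversely, suppose that solutions with $\tau\to0$ converge to $P$. The new face has diameter $O(\tau)$, so $\sum\ell_{ca}m_a=O(\tau^2)$. Dividing by $\tau$ shows that every limit of $n_c$ is a critical point of $u$ in $\Delta$. So these solutions lie on the curve just found.

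\emph{Closedness.} The argument is that of Tutte's spring theorem \cite{Tut}. Let solutions converge to $(\rho,K)$ as in Lemma~\ref{lem:compact}, at times converging to a time with cell decomposition $T_0$. On $T_0$, \eqref{eq:sol} shows that $\lim\ell_e=0$ if and only if $\lim\theta_e=0$. Off $T_0$ we have $\lim\ell_e=0$. So Lemma~\ref{lem:principal} applies. The components of $\wT_0$ are infinite and $3$-connected, so a non-empty finite set of vertices has at least three outside neighbors. We show that all vertices of $\wT_0$ are principal.

Suppose that $i$ is not principal, but that $\lim n_i$ is the normal of a face $F$ of $K$. If $F_i$ converged to a segment, it would have two edges of positive limit length and angle, with opposite conormals. The two neighboring half-spaces would then confine $F$ to a line, which is impossible. So $F_i$ converges to a point, and all neighbors of $i$ have the same limit normal. The finite set of such $i$ therefore has at most one outside neighbor, namely the principal vertex of $F$. Hence it is empty.

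Now fix a vertex or an edge of $K$. Consider the finite set of those $i$ whose limit plane meets $K$ exactly in that cell. An edge of $\wT_0$ leaving this set has positive limit angle, hence positive limit length. For a vertex of $K$ this is impossible. For an edge of $K$, it must end at one of the two principal vertices of the adjacent faces. So this set is empty too.

Thus all vertices of $\wT_0$ are principal. Their limit normals are distinct, so all edges of $T_0$ have positive limit angle and length. The limit is a $p$-solution.
\end{proof}

\subsection{A priori bounds}\label{sec:walls}
Put $\Phi=2\Vol-\frac1{p+1}\sum\ell_e\theta_e$. Along a family of $p$-solutions, the Schl\"afli formula gives
\begin{equation}\label{eq:Phi}
d\Phi=\frac p{p+1}\sum_e\ell_e\theta_e\,d\log w_e=-\frac1{p+1}\sum_e\theta_e^{p+1}\,d(w_e^{-p}).
\end{equation}
This will bound the volume from below.

We turn to the edge lengths. Edge paths in $T$ are measured with $w$. A \emph{cycle} is a simple closed edge path, and it is \emph{short} if its length is $<2\pi$. A \emph{shortcut} of a cycle $\gamma$ is a path joining two vertices of $\gamma$ which is strictly shorter than both arcs of $\gamma$ between them. If there is a shortcut, then there is one that meets $\gamma$ only at its ends.

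We call $(T,w)$ \emph{wide} if every closed edge path of length $\leq2\pi$ is null-homotopic in $M$. A \emph{wall} is a cycle $\gamma$ of length $2\pi$, without shortcut, such that:
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $\gamma$ is not contained in a closed disc bounded by a short cycle;
\item\label{W2} $\gamma$ is not the link of a vertex all of whose edges have weight $<\pi/2$.
\end{enumerate}

The next proposition adapts the compactness argument of \cite{RH}.

\begin{proposition}\label{prop:walls}
Let $Z\subset(0,\infty]^{E(T)}$ be a compact set of weights, all of which are wide and without walls. If $\Lambda$ is large, and $p$ is large depending on $\Lambda$, then no $P\in\cA_T$ with $\Theta_p(P)\in Z$ has $\Lambda\leq\max\ell_e\leq\Lambda+1$.
\end{proposition}
\begin{proof}
Otherwise there are $p_\nu\to\infty$ and $p_\nu$-solutions $P_\nu$, with weights converging to some $w\in Z$, such that $\max\ell_e\to\infty$ and $(\max\ell_e)^{1/p_\nu}\to1$. By \eqref{eq:sol}, $\limsup\theta_e\leq w_e$ for all $e$, and $\theta_e\to w_e$ whenever $\ell_e\to\infty$.

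Fix an edge of $\wT$ whose length tends to $\infty$, and an integer $N>2+2\pi/\min w_e$. Consider the faces within combinatorial distance $N$ of this edge, and project their vertices to the line containing it. There are boundedly many such vertices. So the edge contains an interval, of length tending to $\infty$, that is free of projections. Let $o$ be its midpoint and $\Pi$ the orthogonal plane through $o$. Any edge of these faces that crosses $\Pi$ has length tending to $\infty$. It crosses $\Pi$ at distance $o(1)$ from $o$, at an angle $\pi/2+o(1)$.

Follow the boundary of the convex set $K_\nu\cap\Pi$, starting from $o$. Each of its first $N$ corners is close to $o$ and has exterior angle $w_e+o(1)$. So the boundary closes up in fewer than $N$ steps, and its exterior angles add up to $2\pi+o(1)$. After extraction, we obtain a fixed cycle $\tilde\gamma$ of $\wT$ with $w(\tilde\gamma)=2\pi$.

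The plane $\Pi$ cuts each face along $\tilde\gamma$ into two polygons, each with two almost right angles on $\Pi$. By the Gauss--Bonnet formula, both angles of $\tilde\gamma$ at the corresponding vertex of $K_\nu^*$ are at least $\pi-o(1)$. Take an ultralimit of the CAT(1) components containing $\tilde\gamma$. In it, $\tilde\gamma$ is a closed local geodesic of length $2\pi$, hence an isometrically embedded circle \cite[II.1.4]{BH}. So $\tilde\gamma$ has no shortcut. Its vertices lie in no ball of radius $<\pi/2$, since such a ball is convex and has diameter $<\pi$.

By wideness, $\tilde\gamma$ projects to a cycle $\gamma$, and shortcuts of $\gamma$ lift to shortcuts of $\tilde\gamma$. The statement about balls gives \ref{W2}. With Lemma~\ref{lem:disc}, it also gives \ref{W1}. So $\gamma$ is a wall, a contradiction.
\end{proof}

\section{Injectivity}\label{sec:inj}

Call $w$ \emph{generic} if $\pi$ and the $w_e$ are linearly independent over $\mathbb Q$. This section proves that the approximating maps are injective in the following sense.

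\begin{theorem}\label{thm:inj}
Fix $T$, $L$ and generic weights $w$. Then $w$ has a neighborhood $U$ such that, for all large $p$, the map $\Theta_p$ is injective on $\cA_T(L)\cap\Theta_p^{-1}(U)$.
\end{theorem}

Call $(T,w)$ \emph{ambiguous} if, for some $L$ and arbitrarily large $p$, it has two distinct $p$-solutions in $\cA_T(L)$.

\begin{lemma}\label{lem:raise}
Consider a path of wide weighted triangulations without walls. Suppose that, along families of $p$-solutions with bounded edge lengths, $\Phi$ decreases by at most $o(1)$ as $p\to\infty$. If the start of the path is ambiguous, then so is its end. The hypothesis on $\Phi$ holds when $T$ is fixed and the weights are non-decreasing.
\end{lemma}
\begin{proof}
Take $\Lambda>L$ as in Proposition~\ref{prop:walls}. For large $p$, the edge lengths stay below $\Lambda+1$ along both families. The volume stays above $1/L-o(1)$, because $2\Vol\geq\Phi$. So Proposition~\ref{prop:cont} applies along the whole path. The last claim follows from \eqref{eq:Phi}.
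\end{proof}

\subsection{Replacing a disc}
If $(T,w)$ is wide and ambiguous, then every short cycle bounds a disc in $\partial M$. Indeed, it lifts to a closed curve, which has length $<2\pi$ in the dual of a $p$-solution for large $p$. Lemma~\ref{lem:disc} then applies.

\begin{lemma}\label{lem:replace}
Let $(T,w)$ be wide, generic and ambiguous. Let $\gamma$ be a short cycle without shortcut, bounding a disc $D$. Replace the triangulation of $D$ by the cone over $\gamma$, and give all new edges the same weight $r>w(\gamma)/4$. The result is wide and ambiguous. If $\gamma$ has three edges, the same holds when $D$ is replaced by a single triangle.
\end{lemma}
\begin{proof}
\emph{The path.} Take $R\geq7$ larger than $r$ and than all weights. First raise the weights of the interior edges of $D$ to $R$. Next pass to the new triangulation by flips, insertions and removals inside $D$, each beginning and ending with interior weights $R$. Finally, in the case of the cone, lower the interior weights together to $r$.

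The second stage is possible for the following reasons. Insert a vertex if $D$ has no interior vertex. Remove each chord of $\gamma$ in $D$ by inserting a vertex next to it and flipping it. The interior vertices now span a connected graph. If there are at least two, then some edge $xy$ between them lies in no non-facial $3$-cycle. This is clear if $D$ contains no non-facial $3$-cycle other than $\gamma$. Otherwise take an innermost one, a vertex $x$ of it which is interior to $D$, and a neighbor $y$ of $x$ strictly inside it.

Flip edges at $y$, one after another, into edges at $x$, until $y$ is trivalent. Then remove $y$. This creates no double edge and no chord. Repeating, we reach the cone. If $\gamma$ has three edges, its apex can be removed.

\emph{There are no walls.} At all times, a path that meets $\gamma$ only at its two ends, and is not an edge of $\gamma$, is strictly longer than the shorter arc between them. In the first stage this follows from genericity. Later, a path through the interior of $D$ has length $>w(\gamma)/2$. Replacing such paths by arcs of $\gamma$ shows that wideness persists.

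By genericity, a wall $\gamma'$ would contain an interior edge of $D$. By \ref{W1}, it is not contained in $D$. So it contains an arc crossing the interior of $D$ between two distinct vertices of $\gamma$. Since $\gamma'$ has no shortcut, the rest of $\gamma'$ is no longer than the shorter arc of $\gamma$ between these vertices. It therefore lies in $\gamma$. Thus $\gamma'\subset D$, a contradiction.

\emph{The function $\Phi$.} By \eqref{eq:Phi}, $\Phi$ does not decrease in the first stage, and it changes by $O((\pi/7)^p)$ in the second. For the third stage, it is enough to show that the edges at the apex $c$ have length $o(1)$.

Suppose not. Take a sequence of solutions with $p\to\infty$ along which the lengths converge, and call an edge of $F_c$ \emph{long} if its limit length is positive. There are at least two long edges, and their angles are at least $r-o(1)$. Fix $\varrho$ with $w(\gamma)/4<\varrho<\min(r,\pi/2)$. By Lemma~\ref{lem:disc}, a lift of $D$ lies in a ball of radius $\varrho$ in $K^*$. Let $z$ be its center. For a long edge $cj$, the spherical law of cosines shows that $z\neq c$, and that the comparison angle at $c$ between $z$ and $j$ has cosine at least
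\[
\cos\varrho-\max(\cos r,0)-o(1)>0 .
\]
So the long edges leave $c$ within an arc of directions of length at most $\pi-\delta$, for some fixed $\delta>0$. The circle of directions at $c$ has length $>2\pi$. Hence $\partial F_c$ turns by more than $\pi+\delta$ between two consecutive long edges, which are joined by an arc of length $o(1)$. This is impossible for a convex polygon. Lemma~\ref{lem:raise} now applies.
\end{proof}

\subsection{Raising the weights}
\begin{lemma}\label{lem:large}
If some weighted triangulation is wide, generic and ambiguous, then so is one in which all weights exceed $\pi/2$ and every short cycle bounds a triangle.
\end{lemma}
\begin{proof}
Let $e$ be an edge with $w_e<\pi/2$. We raise $w_e$ above $\pi/2$ without creating any other weight $<\pi/2$. Call a cycle \emph{critical} if it contains $e$, is short, has no shortcut, and its other edges have total weight $>3\pi/2$. We use induction on the number of critical cycles. Note that a cycle through $e$ which has a shortcut keeps one when $w_e$ increases.

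Suppose that no cycle without shortcut reaches length $2\pi$ while $w_e$ increases to $\pi/2$. Then Lemma~\ref{lem:raise} lets us raise $w_e$ to a generic value slightly above $\pi/2$, and we are done with $e$.

Otherwise, let $t<\pi/2$ be the first value of $w_e$ at which such a cycle $\gamma$ has length $2\pi$. Then $\gamma$ is critical. For a small generic $\delta>0$, we proceed in four steps.
\begin{enumerate}
\item Raise $w_e$ to $t-\delta$.
\item Apply Lemma~\ref{lem:replace} to $\gamma$, with $r=\pi/2-\delta/8$. Let $c$ be the apex.
\item Raise $w_e$ to $t+\delta$.
\item Raise the weights at $c$ to generic values in $(\pi/2,\pi/2+\delta)$.
\end{enumerate}
There is no wall in step (1), by the choice of $t$. For small $\delta$, a wall in step (3) or (4) would have length exactly $2\pi$ when $w_e=t$ and the weights at $c$ equal $\pi/2$. If it passed through $c$, it would contain a path of $T$ of length $\pi$. This contradicts genericity, since $t=2\pi-w(\gamma-e)$. So it avoids $c$, and genericity forces it to be $\gamma$. But $\gamma$ has length $2\pi$ only during step (3), when it violates \ref{W2}. Hence the result is wide, generic and ambiguous.

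We count its critical cycles. The cycle $\gamma$ is no longer short. A critical cycle avoiding $c$ was critical before. Indeed, an earlier shortcut could have been pushed out of the interior of the disc bounded by $\gamma$, and it would still be a shortcut.

Suppose that a critical cycle passes through $c$. It consists of two edges at $c$ and a path $\beta\ni e$ of length $<\pi$. No inner vertex of $\beta$ lies on $\gamma$, since the edge from it to $c$ would be a shortcut. Also $\beta$ is no longer than either arc of $\gamma$ between its ends. By genericity, for $w_e$ near $t$ every path outside $\gamma$ is strictly longer than the shorter arc. So $\beta=e$. The other two edges then have total weight $<3\pi/2$, a contradiction. Thus the number of critical cycles has dropped.

We may therefore assume that all weights exceed $\pi/2$. A short cycle then has three edges and no shortcut. If it does not bound a triangle, apply the last case of Lemma~\ref{lem:replace}. This reduces the number of vertices, so the process stops.
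\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Suppose that the theorem fails. Then there are $p_\nu\to\infty$ and weights $w_\nu\to w$, each with two distinct $p_\nu$-solutions in $\cA_T(L)$. The group $\Gamma$ is finitely generated and linear, hence residually finite. So $(T,w)$ becomes wide in some finite cover of $M$. Distinct solutions lift to distinct solutions, because the normals determine the holonomy.

No closed edge path in the cover has length $2\pi$. Hence a small ball around the lifted weights consists of wide weights without walls. Choose a generic point of this ball that is larger than the lift of $w$ on every edge, and raise the lifts of $w_\nu$ to it. The proof of Lemma~\ref{lem:raise} shows that this point is ambiguous. We replace $M$ by the cover, and take $(T,w)$ as in Lemma~\ref{lem:large}.

Let $p$-solutions in $\cA_T(L)$, with $p\to\infty$, converge to $(\rho,K)$ as in Lemma~\ref{lem:compact}. An edge of positive limit length has $\theta_e\to w_e>\pi/2$. So Lemma~\ref{lem:principal} applies, and the faces of $K$ are compact. Consider a point on an edge of $K$ that is not a limit of vertices. The limit angles of the edges passing near it add up to the exterior angle of $K$, which is $<\pi$. So there is exactly one such edge. Thus the dual graph of $K$, weighted by its angles, is a subgraph of $(\wT,w)$.

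The faces around a vertex of $K$ form a short cycle, which bounds a triangle of $\wT$. The two ends of an edge of $K$ give the two triangles of $\wT$ at the dual edge. So these triangles fill a union of components of $\wT$. Every component contains a principal vertex, so they fill $\wT$. Hence the limit lies in $\cA_T$ and has angles $w$.

By Theorem~\ref{thm:pro}, our two sequences of solutions converge to the same point of $\cA_T$. By \eqref{eq:semi}, the angle map is a local diffeomorphism at that point, and $\Theta_p$ co
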